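\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,a4wide}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Facts}[Definition]{Facts}
\newtheoremstyle{preview}{3pt}{3pt}{\itshape}{\parindent}{\bfseries}{.}{ }{\thmnote{#3}}
\theoremstyle{preview}
\newtheorem*{Preview}{}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Separable Rational Connectedness in Families]{Separable Rational Connectedness\\ is not a Deformation Invariant}
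\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that separable rational connectedness is not a closed condition in smooth projective families, in equal as well as in mixed characteristic. In characteristic $2$ we give a counterexample of dimension $3$, the smallest dimension possible. It is a smooth threefold with a non-zero $2$-form that deforms to separably unirational threefolds and lifts to an Artin--Mumford threefold. Then we construct, in every positive characteristic, smooth limits of separably rationally connected varieties that contain no free rational curve.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}

A smooth projective curve is rational if and only if it has genus zero. Hence rationality of curves is constant in smooth families. The same holds for surfaces, in every characteristic.

In 1992, Koll\'ar, Miyaoka and Mori \cite{KMM} extended this to higher dimensions over the complex numbers: if one member of a smooth projective family with connected base is rationally connected, then all members are.

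In positive characteristic, rational connectedness is a rather weak property, which even surfaces of general type may have \cite{Sho}. The notion that retains the consequences known from characteristic zero is {\em separable rational connectedness}, i.e., the existence of a very free rational curve. This is an open condition in smooth projective families \cite[Theorem IV.3.11]{Ko2}. The proof that it is also closed relies on generic smoothness, and it leaves the following question:
\begin{quote}
Is a smooth specialisation of a separably rationally connected variety again separably rationally connected? In particular, is this true for a good reduction of a rationally connected variety of characteristic zero?
\end{quote}

There are positive answers for special families. For example, Starr, Tian and Zong \cite{STZ} treat Fano complete intersections of index at least $2$ when the characteristic exceeds the degrees. In the other direction, Koll\'ar \cite{Ko1} specialised Fano varieties to inseparable covers that are not separably uniruled, but these covers are singular. Recently, Waldron and Witaszek \cite{WW} found a smooth Fano fourfold in characteristic $2$ without free rational curves. Their result concerns a single variety, whereas the question asks for one with a separably rationally connected deformation. To our knowledge, it has remained open.
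\medskip

In this article we show that the answer is negative. By Proposition \ref{surfaces}, a counterexample has dimension at least $3$, and this dimension occurs.

\begin{Preview}[Theorem \ref{threefold}]
Over every algebraically closed field of characteristic $2$ there exists a smooth projective threefold $X$ with the following properties.
\begin{enumerate}
\item $H^0(X,\Omega_X^2)\neq0$. In particular, $X$ is not separably rationally connected.
\item $X$ has a deformation in characteristic $2$ whose generic fibre is separably unirational.
\item $X$ has a lifting to characteristic zero whose generic fibre is unirational.
\end{enumerate}
\end{Preview}

The threefold $X$ is the blow-up of an inseparable quartic double solid in its ten singular points. The $2$-form comes from Koll\'ar's construction \cite{Ko1}, which was applied to stable rationality by Totaro \cite{To} and by Colliot-Th\'el\`ene and Pirutka \cite{CTP}.

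The difficulty is to deform $X$. A general deformation of the double solid smooths the singular points and so it does not induce a deformation of $X$. We keep all ten points by realising the double solid as a limit of discriminant covers of webs of quadrics. In characteristic zero, these covers are the threefolds of Artin and Mumford \cite{AM}.
\medskip

In higher dimensions we obtain examples in all characteristics. Here the special fibre is not even separably uniruled.

\begin{Preview}[Theorem \ref{allp}]
Let $k$ be algebraically closed of characteristic $p>0$ and let $n\geq p+1$. There exists a smooth projective variety of dimension $2n-2$ over $k$ without free rational curves that has deformations over $k[[t]]$ and over the Witt ring $W(k)$ whose generic fibres are separably rationally connected.
\end{Preview}

The special fibres are among Shimada's Frobenius incidence varieties \cite{Shm}, which depend on two exponents. That such varieties fail to be separably rationally connected for large exponents is shown in \cite[Section 6]{SA}. We use that one exponent can be kept equal to $p$, so that a general deformation is a Fano fibration.

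\begin{Preview}[Corollary \ref{notclosed}]
In every characteristic $p>0$, neither separable rational connectedness nor separable uniruledness is closed in smooth projective families, and neither is preserved by good reduction from characteristic zero.
\end{Preview}

\section{Free curves in families}

We fix the terminology and collect some known results. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $R$ is a complete discrete valuation ring with maximal ideal $\mm$, residue field $k$ and field of fractions $K$.

\begin{Definition}
A {\em deformation} of a smooth projective $k$-variety $X$ over $R$ is a smooth projective morphism $\cX\to\Spec R$ with special fibre $X$. It is a {\em lifting} if $K$ has characteristic zero. Properties of the {\em generic fibre} always refer to $\cX_\Kbar$.
\end{Definition}

Let $X$ be a smooth projective variety over an algebraically closed field. A non-constant morphism $\sigma:\PP^1\to X$ is {\em free} if $\sigma^*T_X$ is globally generated, and {\em very free} if $\sigma^*T_X$ is ample. The variety is {\em separably unirational} if its function field has a finite separable extension that is purely transcendental over the ground field.

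\begin{Facts}[{\cite[Sections IV.1 and IV.3]{Ko2}}]\label{facts}
Let $X$ be as above.
\begin{enumerate}
\item $X$ is separably uniruled if and only if it contains a free curve. It is separably rationally connected if and only if it contains a very free curve.
\item If $X$ is separably unirational, then it is separably rationally connected.
\item If $X$ is separably rationally connected, then $H^0(X,\Omega_X^i)=0$ for all $i>0$.
\item Separable rational connectedness is open in smooth projective families.
\end{enumerate}
\end{Facts}

In dimension at most $2$ our question is answered by classification.

\begin{Proposition}\label{surfaces}
Let $\cX$ be a deformation of a curve or a surface $X$. If the generic fibre is separably uniruled (resp.\ separably rationally connected), then so is $X$.
\end{Proposition}

\begin{proof}
For curves, both properties mean that the genus is zero. A surface is separably uniruled if and only if its Kodaira dimension is $-\infty$. It is separably rationally connected if and only if moreover $b_1=0$, in which case it is rational. The $\ell$-adic Betti numbers of the two fibres agree, and so do their Kodaira dimensions by \cite[Theorem 9.1]{KU}.
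\end{proof}

The next two results are needed in Section \ref{allpsection} only. They hold over any algebraically closed field.

\begin{Theorem}[Zhu \cite{Zh}, see also \cite{CZ}]\label{zhu}
A general hypersurface of degree $d\leq N$ in $\PP^N$, $N\geq2$, is separably rationally connected.
\end{Theorem}

\begin{Theorem}[de Jong, Starr]\label{djs}
Let $g:Z\to\PP^1$ be a morphism from a smooth projective variety whose geometric generic fibre is smooth and separably rationally connected. Then $g$ has a section $\sigma$ such that $g$ is smooth along $\sigma$ and $\sigma^*T_{Z/\PP^1}$ is ample.
\end{Theorem}

\begin{proof}
A section exists by the main theorem of \cite{dJS}. Since $Z$ is smooth, $g$ is smooth along every section. Ampleness is achieved by the usual smoothing of a comb whose teeth are very free curves in general fibres, see \cite[Section II.7]{Ko2} and \cite{dJS}.
\end{proof}

\section{Inseparable quartic double solids}\label{solids}

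In this section $p=2$. We construct the threefold $X$ and its $2$-form. The local analysis is that of \cite{Ko1} and \cite[Section V.5]{Ko2}. We go through it because our quartics are not general.

Let $x_1,\dots,x_4$ be coordinates on $\PP^3$, and let $m=(m_{ij})$ be six linear forms, indexed by the unordered pairs of distinct indices. We set
\begin{equation}\label{fm}
f_m\,:=\,\sum_{i<j}x_ix_j\,m_{hl}^2\,,\qquad\text{where }\{i,j,h,l\}=\{1,2,3,4\}.
\end{equation}

The differential of a quartic $f$ is a section $df$ of $\Omega^1_{\PP^3}(4)$, since the degree is even. Its zeros are the {\em critical points} of $f$. Let
$$
f\,=\,f_0+f_1+f_2+f_3+f_4
$$
be the Taylor expansion in affine coordinates $y_1,y_2,y_3$ centred at a point. The point is critical if and only if $f_1=0$. The polar form of $f_2$ is alternating, and so it has rank $0$ or $2$.

\begin{Definition}
A critical point is {\em simple} if the polar form of $f_2$ has rank $2$ and $f_3$ does not vanish on its radical.
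\end{Definition}

\begin{Lemma}\label{normalform}
At a simple critical point there exist formal coordinates $y_1,y_2,y_3$ and a power series $g$ such that $f=g^2+y_1y_2+y_3^3$.
\end{Lemma}

\begin{proof}
After subtracting a square and a linear change of coordinates we have $f=y_1y_2+(\text{terms of order}\geq3)$, where $y_3^3$ has a non-zero coefficient. Substitutions $y_i\mapsto y_i+(\text{terms of order}\geq2)$ for $i=1,2$ remove, order by order, all higher terms that are divisible by $y_1$ or $y_2$. They do not change the coefficient of $y_3^3$. We arrive at $y_1y_2+\varphi(y_3)$. The even part of $\varphi$ is a square, and the odd part is $y_3^3$ times a unit. This unit has a cube root, which we absorb into $y_3$.
\end{proof}

\begin{Lemma}\label{tenpoints}
For general $m$, the quartic $f_m$ has exactly ten critical points, and all of them are simple.
\end{Lemma}

\begin{proof}
Let $V$ be the space of quartics spanned by all monomials except $x_1x_2x_3x_4$. It is also the span of the products $\ell_1\ell_2\ell_3^2$ of linear forms, and hence it is invariant under $\mathrm{GL}_4$. Every element of $V$ is uniquely of the form $f_m+g^2$ with a quadric $g$, and its coefficients are the squares of those of $m$ and $g$. Adding $g^2$ affects neither the critical points nor their simplicity. Thus we may consider a general $f\in V$.

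Fix a point of $\PP^3$, which by invariance we may take to be $(0:0:0:1)$. As $f$ runs through $V$, the Taylor terms $f_1,f_2,f_3$ vary independently. The first two are arbitrary, and $f_3$ is an arbitrary combination of the monomials $y_iy_j^2$, including the $y_i^3$. So being critical at the point imposes three linear conditions. Write $c_{ij}$ for the coefficient of $y_iy_j$ in $f_2$. The critical point fails to be simple if and only if $f_3(c_{23},c_{13},c_{12})=0$, which is one further non-trivial condition. Since $\PP^3$ has dimension $3$, a general $f\in V$ has only simple critical points.

By Lemma \ref{normalform}, the zero scheme of $df$ is given at each of them by $(y_1,y_2,y_3^2)$, and so it has length $2$ there. Its total length is $c_3(\Omega^1_{\PP^3}(4))$. By the Euler sequence, this is the coefficient of $H^3$ in $(1+3H)^4/(1+4H)$, namely
$$
108-216+192-64\,=\,20\,.\qedhere
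$$
\end{proof}

We fix such an $m$. Let $\VV$ be the total space of $\OO_{\PP^3}(2)$, with fibre coordinate $z$, and let
$$
Y\,:=\,\{z^2+f_m=0\}\,\subset\,\VV\,.
$$
The projection $\pi:Y\to\PP^3$ is a purely inseparable double cover. By the Jacobian criterion, $Y$ is singular precisely above the ten critical points. After replacing $z$ by $z+g$, each singularity has the formal equation
\begin{equation}\label{cusp}
z^2+y_1y_2+y_3^3\,=\,0\,.
\end{equation}

\begin{Proposition}\label{twoform}
The blow-up $X$ of $Y$ in its ten singular points is a smooth projective threefold with $H^0(X,\Omega^2_X)\neq0$.
\end{Proposition}

\begin{proof}
The exceptional divisor above a singular point is the irreducible quadric $z^2+y_1y_2=0$. It is covered by the charts belonging to $y_1$, $y_2$ and $y_3$. There the blow-up of (\ref{cusp}) is given by
$$
z^2+y_2+y_1y_3^3=0\,,\qquad z^2+y_1+y_2y_3^3=0\,,\qquad z^2+y_1y_2+y_3=0\,,
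$$
respectively. Hence $X$ is smooth.

Let $Y^\circ$ be the smooth locus of $Y$. Locally, $\Omega^1_Y$ is generated by $\pi^*\Omega^1_{\PP^3}$ and $dz$, subject to the single relation $df_m=0$. Therefore
$$
\cQ\,:=\,\operatorname{coker}\big(df_m:\pi^*\OO(-4)\to\pi^*\Omega^1_{\PP^3}\big)
$$
is a subbundle of rank $2$ of $\Omega^1_{Y^\circ}$. Wedging with $df_m$ identifies $\Lambda^2\cQ$ with $\pi^*(\omega_{\PP^3}(4))\cong\OO_{Y^\circ}$. Thus a generator of $\omega_{\PP^3}(4)$ yields a nowhere vanishing $2$-form $\eta$ on $Y^\circ$.

Near a singular point we have $df_m=y_2\,dy_1+y_1\,dy_2+y_3^2\,dy_3$. So, up to a unit,
$$
\eta\,=\,\frac{dy_2\wedge dy_3}{y_2}\,.
$$
In the chart belonging to $y_2$ we write $y_3=y_2u$ and obtain $dy_2\wedge du$, which is regular. This chart contains the generic point of the exceptional divisor. Hence $\eta$ has no poles on $X$.
\end{proof}

\section{The discriminant double cover}

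We now explain where the quartics (\ref{fm}) come from. Consider the universal quadratic form in four variables
$$
Q\,=\,\sum_i q_i\xi_i^2\,+\,\sum_{i<j}m_{ij}\xi_i\xi_j
$$
over $\ZZ$. Its Gram matrix $M$ has diagonal entries $2q_i$ and off-diagonal entries $m_{ij}$. We set
$$
u_1:=m_{12}m_{34}\,,\qquad u_2:=m_{13}m_{24}\,,\qquad u_3:=m_{14}m_{23}
$$
and, again with $\{i,j,h,l\}=\{1,2,3,4\}$,
\begin{align*}
P(m)&:=u_1+u_2+u_3\,, & A(q,m)&:=\sum_{i<j}q_iq_j\,m_{hl}^2\,,\\
S(m)&:=u_1u_2+u_1u_3+u_2u_3\,, & B(q,m)&:=\sum_i q_i\,m_{jh}m_{jl}m_{hl}\,.
\end{align*}
Here $A$ has six summands and $B$ has four. Sorting permutations by their cycle type, we find
\begin{align*}
\det M&\,=\,16\,q_1q_2q_3q_4-4A+4B+(u_1^2+u_2^2+u_3^2)-2S\\
&\,=\,16\,q_1q_2q_3q_4-4A+4B+P^2-4S\,.
\end{align*}
Hence the polynomial
$$
D(w,q,m)\,:=\,w^2+Pw+A-B+S-4\,q_1q_2q_3q_4
$$
satisfies
\begin{equation}\label{disc}
4D\,=\,(2w+P)^2-\det M\,.
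\end{equation}
The equation $D=0$ defines the classical {\em discriminant double cover} of the space $\PP^9$ of quadrics. Away from characteristic $2$ it extracts a square root of $\det M$. In characteristic $2$ it is the cover given by the Arf invariant.

\begin{Lemma}\label{reducible}
Over an algebraically closed field of any characteristic, let $\Sigma\subset\PP^9$ be the variety of quadratic forms that are products of two linear forms.
\begin{enumerate}
\item $\Sigma$ has dimension $6$ and degree $10$.
\item Above every point of $\Sigma$ there is a point at which $D$ and all its partial derivatives vanish.
\end{enumerate}
\end{Lemma}

\begin{proof}
The multiplication map $\PP^3\times\PP^3\to\Sigma$ is finite and generically two-to-one on points. By unique factorisation, its differential is injective at every pair of independent linear forms. So it has degree $2$. It pulls $\OO(1)$ back to $\OO(1,1)$, which gives $\deg\Sigma=\frac12\binom63=10$.

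For the second assertion we substitute $Q=\ell\ell'$, where $\ell$ and $\ell'$ have indeterminate coefficients. We work in the polynomial ring over $\ZZ$ in these eight coefficients. There $M$ has rank $2$, and so $\det M$ and its partial derivatives with respect to the $q_i$ and $m_{ij}$ vanish. From $\det M=0$ we see that $4$ divides $P^2$. Hence $w:=-P/2$ has integral coefficients. By (\ref{disc}), the polynomial $4D$ and its partial derivatives vanish at $(w,q,m)$. Our ring is torsion free, and so the same is true for $D$. These are identities over $\ZZ$, which specialise to every field.
\end{proof}

\section{Deformation and lifting}

We return to $p=2$ and to the double solid $Y$ of Section \ref{solids}. Adding a term linear in $z$ makes an inseparable double cover separable, and lifting the coefficients of its equation lifts the cover. For surfaces this is carried out in \cite[Sections 6 and 7]{Li}. We have to do both while preserving the ten singular points.

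Assume that we are given
\begin{equation}\label{ab}
a,b\in\mm\qquad\text{with}\qquad ab=2\quad\text{and}\quad b\neq0\,.
\end{equation}
The relation $ab=2$ is the one that governs group schemes of order $2$, cf.\ \cite{TO}. We are interested in two cases:
\begin{itemize}
\item[-] $R=k[[t]]$ with $a=0$ and $b=t$,
\item[-] $R=W(k)[\sqrt2]$ with $a=b=\sqrt2$.
\end{itemize}

Let $\tilde m=(\tilde m_{ij})$ be linear forms over $R$ that reduce to the $m_{ij}$. We rescale the discriminant cover by setting $\Phi:=b^2\,D(z/b,\,x/b,\,\tilde m)$, that is,
\begin{equation}\label{family}
\Phi\,=\,z^2+b\,P(\tilde m)\,z+A(x,\tilde m)-b\,B(x,\tilde m)+b^2S(\tilde m)-a^2x_1x_2x_3x_4\,.
\end{equation}
This polynomial has coefficients in $R$ and reduces to $z^2+f_m$. Thus $\cY:=\{\Phi=0\}\subset\VV_R$ is a flat double cover of $\PP^3_R$ with special fibre $Y$.

\begin{Lemma}\label{choice}
We can choose $\tilde m$ such that $\cY_\Kbar$ has at least ten singular points and such that the quadric $P(\tilde m)=0$ in $\PP^3_\Kbar$ is smooth.
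\end{Lemma}

\begin{proof}
The generic fibre is the pull-back of the discriminant cover along the linear embedding
$$
\PP^3\to\PP^9,\qquad x\mapsto(x/b,\,\tilde m(x))\,.
$$
As $\tilde m$ runs through $\Kbar{}^{24}$, the images form a dense open subset of the Grassmannian. By Lemma \ref{reducible} and Bertini's theorem, a general one meets $\Sigma$ in ten distinct points, and $\cY_\Kbar$ is singular above each of them. The quadric $P(\tilde m)=0$ is smooth for general $\tilde m$, since $x_1x_2+x_3x_4$ is of this form. Finally, the lifts of $m$ form a translate of $\mm^{\oplus24}$, which is Zariski dense in $\Kbar{}^{24}$.
\end{proof}

We fix such an $\tilde m$. After replacing $R$ by its normalisation in a finite extension of $K$, the ten singular points are $K$-rational. They extend to sections $\sigma_1,\dots,\sigma_{10}$ of $\cY$ over $R$. A local equation of $\cY$ vanishes along these sections together with its relative partial derivatives. In particular, each $\sigma_i$ passes through a singular point of $Y$. The key point is that no two of them collide.

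\begin{Lemma}\label{disjoint}
Every singular point of $Y$ lies on exactly one of the sections $\sigma_i$.
\end{Lemma}

\begin{proof}
There are ten sections and ten points. So it suffices to show that two sections cannot pass through the same point. Suppose they do.

We lift the coordinates of (\ref{cusp}) and identify the completed local ring of $\VV_R$ with $R[[y_1,y_2,y_3,z]]$. Then $\Phi\equiv z^2+y_1y_2+y_3^3$ modulo $\mm$. The derivatives of $\Phi$ with respect to $y_1$ and $y_2$ reduce to $y_2$ and $y_1$. Hence
$$
R[[y_1,y_2,y_3,z]]\,/\,(\partial\Phi/\partial y_1,\,\partial\Phi/\partial y_2)\,\cong\,R[[y_3,z]]\,,
$$
and the image $\Psi$ of $\Phi$ in this ring reduces to $z^2+y_3^3$. Both sections factor through this quotient. They give two distinct points $c,c'\in\mm\times\mm$ at which $\Psi$ and its two partial derivatives vanish.

Write $c'-c=\lambda v$, where $0\neq\lambda\in\mm$ and where $v=(v_1,v_2)\in R^2$ is non-zero modulo $\mm$. The power series $\Psi(c+Tv)\in R[[T]]$ has double zeros at $0$ and at $\lambda$. Thus it is divisible by $T^2(T-\lambda)^2$, and its reduction is divisible by $T^4$. However, this reduction is $\bar v_2^2\,T^2+\bar v_1^3\,T^3$, which is a contradiction.
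\end{proof}

\begin{Proposition}\label{simultaneous}
There exists a deformation $\cX$ of $X$ over $R$ whose generic fibre is the blow-up of $\cY_\Kbar$ in the ten points $\sigma_i$.
\end{Proposition}

\begin{proof}
By Lemma \ref{disjoint}, the sections are disjoint. Let $\rho:\widetilde{\VV}\to\VV_R$ be their blow-up, with exceptional divisor $\mathcal E$. Then $\widetilde{\VV}$ is smooth over $R$, and its formation commutes with passing to the fibres. The equation of $\cY$ lies in the square of the ideal of each section. So
$$
\cX\,:=\,\rho^*\cY-2\mathcal E
$$
is an effective Cartier divisor on $\widetilde{\VV}$. It is projective over $R$, because $\cY$ is.

The singular points of $Y$ have multiplicity exactly $2$, and hence so do the points $\sigma_i$ of the generic fibre. Therefore both fibres of $\cX$ are the strict transforms of the corresponding fibres of $\cY$. By Lemma \ref{disjoint}, the special fibre is $X$. It is a smooth divisor in the special fibre of $\widetilde{\VV}$, and so $\cX$ is smooth over $R$ along $X$. By properness, $\cX$ is smooth over $R$.
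\end{proof}

It remains to study the generic fibre.

\begin{Proposition}\label{unirational}
The generic fibre of $\cX$ is separably unirational.
\end{Proposition}

\begin{proof}
We project from a singular point. Choose linear coordinates $s,y_1,y_2,y_3$ on $\PP^3_R$ such that $\sigma_1$ lies above $(1:0:0:0)$. After replacing $z$ by $z+cs^2$ for a suitable $c\in R$, we may assume that $z$ vanishes on $\sigma_1$. Since $\cY$ is singular along $\sigma_1$, its equation becomes
$$
z^2+(\alpha_1s+\alpha_2)\,z+\beta_2s^2+\beta_3s+\beta_4\,=\,0\,,
$$
where $\alpha_i$ and $\beta_i$ are forms of degree $i$ in $R[y_1,y_2,y_3]$. From (\ref{family}) we get
\begin{equation}\label{linearterm}
\alpha_1s+\alpha_2\,=\,b\,P(\tilde m)+2c\,s^2\,.
\end{equation}
So $\alpha_1$ and $\alpha_2$ reduce to zero. The reductions $\bar\beta_2$ and $\bar\beta_3$ are the Taylor terms of $f_m$ at a simple critical point. In particular, $\bar\beta_2$ is not a square and $\bar\beta_3\neq0$.

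Let $L$ be the function field of the plane $\PP^2_\Kbar$ with coordinates $y_1,y_2,y_3$. Setting $y_3=1$, we see that the function field of $\cX_\Kbar$ is that of the conic
$$
C\,:\quad z^2+(\alpha_1s+\alpha_2r)\,z+\beta_2s^2+\beta_3sr+\beta_4r^2\,=\,0
$$
over $L$. Its half-discriminant
$$
4\beta_2\beta_4+\alpha_1\alpha_2\beta_3-\beta_3^2-\alpha_2^2\beta_2-\alpha_1^2\beta_4
$$
reduces to $\bar\beta_3^2\neq0$. Hence $C$ is smooth.

Now consider the quadric surface $E:\,z^2+\alpha_1z+\beta_2=0$. It is integral over $\Kbar$, because its reduction $z^2+\bar\beta_2=0$ is integral. Thus $E$ is rational, and its function field $L'$ is a quadratic extension of $L$. This extension is separable. Indeed, there is nothing to prove if $K$ has characteristic zero. In characteristic $2$, the form (\ref{linearterm}) equals $b\,P(\tilde m)$. It defines a smooth quadric by Lemma \ref{choice}, which forces $\alpha_1\neq0$.

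The smooth conic $C$ has an $L'$-rational point with $r=0$. So $L'(C)$ is purely transcendental over $L'$, and hence over $\Kbar$. It is a separable quadratic extension of $L(C)$, which is the function field of $\cX_\Kbar$.
\end{proof}

We can now prove our first main result.

\begin{Theorem}\label{threefold}
Over every algebraically closed field of characteristic $2$ there exists a smooth projective threefold $X$ with the following properties.
\begin{enumerate}
\item $H^0(X,\Omega_X^2)\neq0$. In particular, $X$ is not separably rationally connected.
\item $X$ has a deformation in characteristic $2$ whose generic fibre is separably unirational.
\item $X$ has a lifting to characteristic zero whose generic fibre is unirational.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $X$ be the threefold of Proposition \ref{twoform}. The first assertion follows from that proposition and Facts \ref{facts}. For the other two, we apply Propositions \ref{simultaneous} and \ref{unirational} to the two cases listed after (\ref{ab}).
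\end{proof}

\begin{Remark}
By (\ref{disc}), the generic fibre of the lifting is the blow-up of a double solid branched along a quartic symmetroid $\det M=0$, and we may take the symmetroid to be general. This is an Artin--Mumford threefold, see \cite{AM} and \cite{Be}.
\end{Remark}

\section{Examples in every characteristic}\label{allpsection}

Now let $p$ be arbitrary. We fix an integer $n\geq p+1$ and a power $q$ of $p$ with $pq>n^2$. On $\PP^n\times\PP^n$ we consider the forms
$$
F\,:=\,\sum_{i=0}^n x_i\,y_i^p\qquad\text{and}\qquad G\,:=\,\sum_{i=0}^n x_i^q\,y_i
$$
of bidegrees $(1,p)$ and $(q,1)$. Let $X$ be the Frobenius incidence variety $\{F=G=0\}$ over $k$, cf.\ \cite{Shm} and \cite[Section 6]{SA}.

\begin{Proposition}\label{nofree}
The scheme $X$ is a smooth projective variety of dimension $2n-2$. It contains no free rational curve.
\end{Proposition}

\begin{proof}
At a point of $X$, the differential $dF=\sum y_i^p\,dx_i$ is non-zero on the tangent space of the first factor and zero on that of the second. For $dG=\sum x_i^q\,dy_i$ it is the other way round. Hence $X$ is smooth of codimension $2$. It is connected, being a complete intersection of ample divisors. Moreover, $T_X=T_1\oplus T_2$, where
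$$
T_1=\ker\big(dF:\mathrm{pr}_1^*T_{\PP^n}\to\OO_X(1,p)\big),\qquad
T_2=\ker\big(dG:\mathrm{pr}_2^*T_{\PP^n}\to\OO_X(q,1)\big).
$$
It follows that
$$
\det T_1\,\cong\,\OO_X(n,-p)\qquad\text{and}\qquad\det T_2\,\cong\,\OO_X(-q,n)\,.
$$

Let $\sigma:\PP^1\to X$ be a morphism of bidegree $(d,e)$ such that $\sigma^*T_X$ is globally generated. Then both summands have non-negative degree, i.e.,
$$
nd\,\geq\,pe\qquad\text{and}\qquad ne\,\geq\,qd\,.
$$
Together these give $n^2d\geq pq\,d$. Since $pq>n^2$, we obtain $d=0$ and then $e=0$. So $\sigma$ is constant.
\end{proof}

The splitting of $T_X$ uses that $F$ depends inseparably on $y$. We now deform $F$ and leave $G$ unchanged.

\begin{Proposition}\label{general}
Over an algebraically closed field of any characteristic, let $\tilde F$ be a general form of bidegree $(1,p)$. Then $X':=\{\tilde F=G=0\}$ is smooth and separably rationally connected.
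\end{Proposition}

\begin{proof}
The first projection makes $U:=\{G=0\}$ a $\PP^{n-1}$-bundle over $\PP^n$. We fix a line $\ell\subset\PP^n$ and a point $x\in\ell$, and we denote by $U_\ell$ the restriction of this bundle to $\ell$. Since $\OO(1,p)$ is very ample, Bertini's theorem shows that $X'$ and $Z:=X'\cap U_\ell$ are smooth and connected.

The fibre of $Z\to\ell$ above $x$ is a general hypersurface of degree $p\leq n-1$ in $\PP^{n-1}$. It is smooth, and it is separably rationally connected by Theorem \ref{zhu}. By openness, the same holds for the geometric generic fibre. Theorem \ref{djs} provides a section $\sigma:\ell\to Z$ in the smooth locus of $Z\to\ell$ such that $\sigma^*T_{Z/\ell}$ is ample.

At the points of $\sigma$, the fibres of $X'\to\PP^n$ are smooth of dimension $n-2=\dim X'-n$. So this morphism is smooth along $\sigma$, and we obtain an exact sequence
$$
0\,\to\,\sigma^*T_{Z/\ell}\,\to\,\sigma^*T_{X'}\,\to\,T_{\PP^n}|_\ell\,\to\,0\,.
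$$
The outer terms are ample. Hence $\sigma$ is very free.
\end{proof}

\begin{Theorem}\label{allp}
Let $k$ be algebraically closed of characteristic $p>0$ and let $n\geq p+1$. There exists a smooth projective variety of dimension $2n-2$ over $k$ without free rational curves that has deformations over $k[[t]]$ and over the Witt ring $W(k)$ whose generic fibres are separably rationally connected.
\end{Theorem}

\begin{proof}
We take the variety $X$ of Proposition \ref{nofree}. Let $R$ be $k[[t]]$ or $W(k)$. The lifts of $F$ to $R$ are Zariski dense among all forms of bidegree $(1,p)$ over $\Kbar$. So there exists a lift $\tilde F$ to which Proposition \ref{general} applies. We set
$$
\cX\,:=\,\{\tilde F=G=0\}\,\subset\,\PP^n_R\times\PP^n_R\,.
$$
By the Jacobian criterion, $\cX$ is smooth over $R$ along its special fibre $X$, and hence everywhere. Its generic fibre is separably rationally connected by the choice of $\tilde F$.
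\end{proof}

Our two constructions combine as follows.

\begin{Corollary}\label{notclosed}
In every characteristic $p>0$, neither separable rational connectedness nor separable uniruledness is closed in smooth projective families, and neither is preserved by good reduction from characteristic zero.

For separable rational connectedness, there are counterexamples of both kinds in every dimension at least $2p$. If $p=2$, they exist precisely in the dimensions at least $3$.
\end{Corollary}

\begin{proof}
The first assertion follows from Theorem \ref{allp} and Facts \ref{facts}. A product $X\times\PP^r$ is separably rationally connected if and only if $X$ is. So the remaining assertions follow from Theorem \ref{allp} with $n=p+1$, from Theorem \ref{threefold} and from Proposition \ref{surfaces}.
\end{proof}

\begin{Remark}
For separable uniruledness, our smallest counterexample is a fourfold in characteristic $2$, and we do not know whether there is a threefold. We do not claim that the dimension $2p$ is minimal for odd $p$. Our results also leave open what happens in families all of whose fibres are Fano varieties.
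\end{Remark}

\end{document}
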